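\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bD}{\bar D}
\newcommand{\bw}{\bar w}
\newcommand{\bs}{\bar\sigma}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\begin{document}
\title[Massive Einstein-Vlasov system with critical decay]{Global stability of the Minkowski spacetime for the massive Einstein-Vlasov system at the critical decay rate}
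\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Minkowski spacetime is globally stable for the massive Einstein-Vlasov system under small perturbations with scale invariant behavior at spatial infinity. The perturbation of the metric need not decay. The distribution function only has to be $O(\langle x\rangle^{-2}\langle v\rangle^{-q})$ for some $q>4$, with the corresponding bounds on its derivatives, so the total mass may be infinite. These decay rates are optimal. The best previous result, due to X.~Wang, requires the metric to decay like $\langle x\rangle^{-1+}$ and the distribution function to have moments of very high order in $x$ and $v$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The Einstein-Vlasov system describes a gas of particles that interact only through the gravitational field they generate, see \cite{An,Ri}. The unknowns are a Lorentzian metric $g$ of signature $(-,+,+,+)$ and a density $f\ge0$ on the bundle of future directed vectors $v$ with $g(v,v)=-1$. They satisfy
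\begin{equation}\label{EV}
\Ric(g)-\tfrac12R(g)g=\mathbf T,\qquad \mathcal X_gf=0,\qquad
\mathbf T_{\mu\nu}=\int_{\R^3}f\,v_\mu v_\nu\,\frac{dv_1dv_2dv_3}{\sqrt{|\det g|}\,v^0},
\end{equation}
where $\mathcal X_g$ is the geodesic spray. We study perturbations of the solution $(\eta,0)$, where $\eta=\mathrm{diag}(-1,1,1,1)$.

Although the particles are massive, \eqref{EV} has a scaling symmetry. If $(g,f)$ is a solution, then so is $\big(g(\lambda t,\lambda x),\lambda^2f(\lambda t,\lambda x,v)\big)$. The bounds preserved by this symmetry are
\[
g-\eta=O(\epsilon),\qquad \p g=O(\epsilon|x|^{-1}),\qquad f=O(\epsilon|x|^{-2}).
\]
In the momentum variable, the bound $f=O(|v|^{-q})$ guarantees that $\mathbf T$ is finite exactly when $q>4$. The goal of this paper is to show that no further decay is needed for global stability.

\subsection{The PDE formulation in wave coordinates}

We use wave coordinates $(x^\mu)=(t,x)$, that is,
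\begin{equation}\label{gauge}
\Box_gx^\mu=-g^{\alpha\beta}\Gamma^\mu_{\alpha\beta}=0,
\end{equation}
and we set $h^{\mu\nu}:=g^{\mu\nu}-\eta^{\mu\nu}$. Since $g^{\mu\nu}=g(\nabla x^\mu,\nabla x^\nu)$ and $\nabla^2x^\mu=-\Gamma^\mu$, Bochner's formula gives the reduced Einstein equations
\begin{equation}\label{reduced}
\Box_gh^{\mu\nu}=2\,\Gamma^\mu\cdot\Gamma^\nu+2\Ric^{\mu\nu},\qquad \Ric=\mathbf T-\tfrac12g\tr\mathbf T .
\end{equation}
Here $\Gamma^\mu\cdot\Gamma^\nu=g^{\alpha\alpha'}g^{\beta\beta'}\Gamma^\mu_{\alpha\beta}\Gamma^\nu_{\alpha'\beta'}$, and $\Box_g=g^{\alpha\beta}\p_\alpha\p_\beta$ is the scalar wave operator.

\subsubsection{Initial data}
We prescribe on $\Sigma=\{t=1\}$ the induced metric $\bar g$, the second fundamental form $k$ and the density $f_0(x,v)$. They must satisfy the constraint equations, which are the components of the first equation in \eqref{EV} with at least one index normal to $\Sigma$. We take $g_{00}=-1$ and $g_{0i}=0$ on $\Sigma$, and we determine $\p_tg_{0\mu}$ from \eqref{gauge}.

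\subsection{Previous results}

In vacuum, the stability of the Minkowski spacetime was proved by Christodoulou-Klainerman \cite{CK}, and in wave coordinates by Lindblad-Rodnianski \cite{LR}. The decay assumption was weakened by Bieri \cite{Bi}. Any positive rate of decay is now known to suffice, by work of Shen \cite{Sh1}, Luk-Oh-Warnick \cite{LOW} and LeFloch-Ma \cite{LM}. Shen \cite{Sh2} has also treated vacuum data at the scale invariant rate, provided that their sizes on dyadic annuli are square summable.

Less is known in the presence of massive matter. For the massive Einstein-Vlasov system, Rein-Rendall \cite{RR} settled the spherically symmetric case. Without symmetry, Lindblad-Taylor \cite{LT} treated compactly supported $f_0$, and Fajman-Joudioux-Smulevici \cite{FJS} treated data that are exactly Schwarzschild outside a compact set. The massless case was studied in \cite{Ta,BFJST}.

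The closest work to ours is that of X.~Wang \cite{W}. Using the framework of Ionescu-Pausader \cite{IP}, he removed all support assumptions in the massive case. His theorem requires $g-\eta$ to decay like $\langle x\rangle^{-1+}$, and it requires $200$ derivatives of $f_0$ to be small in $L^2_{x,v}$ with the weight $(1+|x|+|v|^{10^{20}})^{2\cdot10^5}$.

\subsection{The main result}

\begin{theorem}\label{main}
Let $q>4$ and $0\le\delta\le10^{-5}\min\{q-4,1\}$. There exist $\epsilon_0,C>0$, depending only on $q$, with the following property. Let $(\bar g,k,f_0)$ satisfy the constraint equations, and assume that for some $0<\epsilon\le\epsilon_0$,
\begin{equation}\label{data}
\begin{aligned}
|\p_x^\alpha(\bar g_{ij}-\eta_{ij})|&\le\epsilon\langle x\rangle^{-\delta-|\alpha|},&&|\alpha|\le21,\\
|\p_x^\alpha k_{ij}|&\le\epsilon\langle x\rangle^{-1-\delta-|\alpha|},&&|\alpha|\le20,\\
|\p_x^\alpha\p_v^\beta f_0|&\le\epsilon\langle x\rangle^{-2-\delta-|\alpha|}\langle v\rangle^{-q-|\beta|},&&|\alpha|+|\beta|\le20.
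\end{aligned}
\end{equation}
Then \eqref{EV} has a unique solution in wave coordinates on $[1,\infty)\times\R^3$ with these data. It is future causally geodesically complete, and
\begin{equation}\label{decay}
|g-\eta|+(t+|x|)^2|\mathbf T|\le C\epsilon(t+|x|)^{-\delta},\qquad |\p g|\le C\epsilon(t+|x|)^{-0.999}.
\end{equation}
\end{theorem}

The main case is $\delta=0$. The case $\delta>0$ shows that $g$ converges uniformly to $\eta$ as soon as the data decay faster than the critical rate by some positive power. By the Sobolev inequality, this case covers the data of \cite{W}.

\begin{remark}[Optimality]
For $q\le4$, the bounds \eqref{data} allow an infinite energy density. For $\delta<0$, completeness fails already when $f_0=0$, because rescaling data whose development contains a trapped surface makes $\epsilon$ arbitrarily small, see \cite{Sh2}. Finally, the Hamiltonian constraint and the first two lines of \eqref{data} force $\mathbf T_{00}\le C\epsilon\langle x\rangle^{-2}$ on $\Sigma$. Hence the spatial decay of $f_0$ cannot be relaxed on its own. We have not tried to minimize the number of derivatives.
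\end{remark}

\begin{remark}[Data of infinite mass]
Let $c_q=\int_{\R^3}\langle v\rangle^{1-q}dv$ and $r=|x|$, and set
\[
k=0,\qquad \bar g=\frac{dr^2}{1-c_q\epsilon'(1-r^{-1}\arctan r)}+r^2d\omega^2,\qquad f_0=\frac{\epsilon'}{1+r^2}(1+\bar g^{ij}v_iv_j)^{-q/2}.
\]
The scalar curvature of $\bar g$ is $2c_q\epsilon'/(1+r^2)=2\mathbf T_{00}$, so the constraints hold. For small $\epsilon'>0$ these data satisfy \eqref{data} with $\delta=0$. The mass of a ball grows linearly with its radius.
\end{remark}

\subsection{Main ideas of the proof}

When $\delta=0$, the light cone of $g$ lies at distance $O(\epsilon t)$ from that of $\eta$, and the error terms are not integrable in time. We therefore work in self-similar variables. There the linear problems have a small damping, which absorbs errors of size $O(\epsilon)$.

\subsubsection{The phase function}
We solve the Hamilton-Jacobi equation $g(du,du)=-2u$, whose flat solution is $(t^2-|x|^2)/2$. The zero set of $u$ is the true light cone. The vector $V=-\nabla u$ gives the velocity around which the particles concentrate at late times. We need $u$ to have one more derivative than the transport equation provides. This is obtained from the Raychaudhuri equation and an elliptic estimate, an idea that goes back to \cite{CK} and was developed for geodesic hyperboloids by Q.~Wang \cite{QW}. The argument requires $V$ to be causal, so outside the cone we extend $u$ by reflection.

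\subsubsection{Energy estimate for the wave part}
We prove an energy estimate whose weight vanishes on the cone. It combines Alinhac's ghost weight \cite{Al} with the interpretation of the cone as a de Sitter horizon, for which compare \cite{BVW}. The weak null structure of \cite{LR} is then used by giving different weights to different components, as in Hintz-Vasy \cite{HV}.

\subsubsection{Energy estimate for the Vlasov part}
We use the velocity of $V$ as the position variable. In these variables, the lifted Lorentz fields and the conserved weights of \cite{FJS0} can be used without the corrections introduced in \cite{FJS,LT}. We add vector fields tangent to the cone, so that the whole nonlinearity becomes a combination of commutation fields. Outside the cone, $V$ is not geodesic. The resulting top order error is removed by a normal form, which allows us to reach every $q>4$.

\subsection{Notation}

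We may assume that $q\le5$. We fix
\[
N=13,\qquad a=\frac{q-4}{100},\qquad\kappa=\frac a{100},\qquad\ve=\epsilon t^{-\delta},\qquad\ve_1=\epsilon^{1/2}t^{-\delta}.
\]
Thus $\delta\le\kappa/10$ and $\ve_1^2\le\ve$. Implicit constants depend only on $q$. The symbols $\p_\mu$ and $\p_t$ always refer to wave coordinates. Tensors are described by their components in wave coordinates, and vector fields act on these components as on scalars. Indices are moved with $g$, and $\nabla$ is the connection of $g$. If $Z$ ranges over a finite family of vector fields, then $Z^{\le j}F$ is the collection of all words of length at most $j$ applied to $F$. An expression such as $\cA\,Zh$ denotes a finite sum of products of the indicated type.

\subsection{Organization}

\begin{enumerate}
\item[$\bullet$] Section \ref{prel} sets up the bootstrap argument and deduces Theorem \ref{main} from the main estimates.
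\item[$\bullet$] Section \ref{basic} collects consequences of the bootstrap assumption.
\item[$\bullet$] Section \ref{metric} proves the energy estimate for the metric.
\item[$\bullet$] Section \ref{point} proves the pointwise estimate for the metric and estimates the phase function.
\item[$\bullet$] Section \ref{vlasov} treats the Vlasov part. It relies only on Sections \ref{prel} and \ref{basic}.
\end{enumerate}

\section{Preliminary}\label{prel}

\subsection{Local theory}

We use the standard local theory of the reduced system, see \cite{CB,Ri}. Fix $5/2<q_0<q-3/2$. There is a unique solution with $|h|<1/100$ on a maximal slab $[1,T^*)\times\R^3$ such that, uniformly locally in $x$,
\[
(h,\p_th)\in H^{21}\times H^{20},\qquad \langle v\rangle^{q_0+|\beta|}\p_x^\alpha\p_v^\beta f\in L^2_{x,v}\quad(|\alpha|+|\beta|\le20).
\]
It satisfies \eqref{gauge} and has finite speed of propagation. If $T^*<\infty$, then either $\sup|h|=1/100$ or $h$ is unbounded in $C^9$. Indeed, a $C^9$ bound on $h$ controls eight weighted derivatives of $f$ through the linear Vlasov equation, and the higher energy inequalities are then linear in their top order norms.

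For small $\epsilon$ we have $T^*>10$. On $\{t\le10\}\cup\{|x|\ge2t\}$,
\begin{equation}\label{local}
\begin{aligned}
|\p^\alpha h|&\lesssim\epsilon(t+|x|)^{-\delta-|\alpha|},&&|\alpha|\le18,\\
|\p^\alpha\p_v^\beta f|&\lesssim\epsilon(t+|x|)^{-2-\delta-|\alpha|}\langle v\rangle^{-q-|\beta|},&&|\alpha|+|\beta|\le16.
\end{aligned}
\end{equation}
To see this, note that the past of a point with $|x|=R\ge2t$ meets $\Sigma$ inside $\{R/3\le|x|\le2R\}$. After rescaling by $R$, we have a problem with data of size $\epsilon R^{-\delta}$ on a bounded time interval. This gives the bound on $h$. The bound on $f$ follows by differentiating the geodesic flow, whose $x$ and $v$ components are symbols in $v$ of orders $0$ and $1$.

\subsection{Coordinates adapted to the light cone}

Let $u$ solve
\begin{equation}\label{HJ}
g(du,du)+2u=0,\qquad u(1,x)=\tfrac12(1-|x|^2),\quad\p_tu(1,x)>0\quad\text{for }|x|\le1.
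\end{equation}
The field $V:=-\nabla u$ satisfies $Vu=2u$ and $\nabla_VV=V$. Hence $u$ is defined on the union of a family of causal geodesics issuing from the closed unit ball, as long as they do not focus. We call this union the \emph{interior}. Put
\[
\varphi=u-\tfrac12(t^2-|x|^2),\qquad\Phi=t^{-2}\varphi,\qquad\zeta_\mu=t^{-1}\p_\mu\varphi .
\]
Let $\chi$ be a radial cutoff with $\chi=0$ on $\{|\xi|\le1/4\}$ and $\chi=1$ on $\{|\xi|\ge1/2\}$. We define new spatial coordinates $y$, and related variables, by
\begin{equation}\label{coord}
x=y\Big(1+\frac{2\chi(\xi)\Phi}{|\xi|^2}\Big)^{1/2},\qquad \xi=\frac yt,\quad s=\log t,\quad\sigma=\frac{1-|\xi|^2}2,\quad\omega=\frac\xi{|\xi|}.
\end{equation}
This is a change of coordinates as long as $\Phi$ and $\zeta$ are small. We have $u=t^2\sigma+(1-\chi)\varphi$, so the interior becomes $\{\sigma\ge0\}$. We call $\{\sigma=0\}$ the cone, and ``near the cone'' means $|\sigma|\le1/4$.

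In the \emph{exterior} $\{\sigma<0\}$, we define $\Phi$ by the reflection of Hestenes \cite{He},
\begin{equation}\label{reflect}
\Phi(s,\sigma,\omega)=\chi_1(\sigma)\sum_{j=1}^{20}c_j\Phi(s,-\sigma/j,\omega),\qquad\sum_{j=1}^{20}c_j(-j)^{-l}=1\quad(0\le l\le19).
\end{equation}
Here $\chi_1=1$ on $[-1/8,0]$ and $\chi_1=0$ on $(-\infty,-1/4]$. We then define $x$ by \eqref{coord}, and we set $u=t^2\sigma$, $\varphi=t^2\Phi$ and $V=-\nabla u$. The relation $u=\frac12(t^2-|x|^2)+\varphi$ remains true, but \eqref{HJ} does not. We measure the defect by
\[
\gamma:=g(\ell,\ell)+2t^{-2}u,\qquad\beta:=\gamma/\sigma,\qquad\text{where }\ell:=V/t .
\]
Both $\gamma$ and $\beta$ vanish in the interior. In view of \eqref{local}, we only need to work in the compact region $\{1\le t\le T,\ |\xi|\le5\}$.

\subsection{Vector fields and norms}

Let $D$ range over $\p_s$ and the $\p_{\xi^i}$. Let $\cZ$ be the set of smooth $s$-independent vector fields tangent to the cone. Over smooth functions of $\xi$, it is generated by $\p_s$ and the boosts
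\[
L_i=\xi^i\p_s+\Lambda_i,\qquad\Lambda_i=(\delta^{ij}-\xi^i\xi^j)\p_{\xi^j}.
\]
This follows from the identities
\begin{equation}\label{split}
Y^k\p_{\xi^k}=Y^k\Lambda_k+(\xi\cdot Y)\,\xi\cdot\p_\xi,\qquad2\sigma\,\xi\cdot\p_\xi=\xi^k\Lambda_k .
\end{equation}
Near the cone, $\cZ$ is also generated by $\p_s$, $\sigma\p_\sigma$ and the rotations $\Omega_{ij}$. We let $Z$ range over either family, since they give equivalent norms. The flat wave operator $\Box_0$ of the coordinates $(t,y)$ satisfies $[t^2\Box_0,Z]=c(\xi)t^2\Box_0$ for $Z=\p_s,L_i$. Near the cone,
\begin{equation}\label{flat}
t^2\Box_0=-2(\p_s-\sigma\p_\sigma)\p_\sigma+C^\infty\cdot Z^{\le2}.
\end{equation}

For $2\le R\le T$ and dyadic $\lambda\le1/8$, let $B_{R,\lambda}=\{R/2\le t\le R,\ \lambda/2\le|\sigma|\le\lambda\}$. Let $B_{R,1/4}$ be the remaining part $\{R/2\le t\le R,\ |\sigma|\ge1/8\}$. Define
\[
\|F\|_{(d)}=\sup_{R,\lambda}\ \lambda^d\Big(\lambda^{-1}\int_{B_{R,\lambda}}|F|^2\,ds\,d\xi\Big)^{1/2}.
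\]
Thus $\|F\|_{(d)}\le1$ means that $F=O(|\sigma|^{-d})$ on average. We write $\|F\|_{(d)}\lesssim\ve$ for $\|F/\ve\|_{(d)}\lesssim1$, and similarly with $\ve_1$. In the coordinates $(s,\log|\sigma|,\omega)$ the boxes have fixed size. Hence the Sobolev and interpolation inequalities for the fields $Z$ hold uniformly on them. In particular, $|F|\lesssim\|Z^{\le3}F\|_{(0)}$.

Set
\[
U=(h,D^{\le1}\Phi),\qquad U'=(h,Z^{\le1}\Phi).
\]
Let $\cA$ denote the smooth functions of $(\xi,U)$, and let $\cA'\subset\cA$ denote those of $(\xi,U')$. The \emph{flat value} of a quantity is its value when $U\equiv0$. Let $\cA_0\subset\cA$ consist of the functions with zero flat value. Then $t\p_\mu\in\cA D$, $\ell\in\cA$ and $\zeta,\gamma\in\cA_0$. The flat value of $\ell^\mu$ is $(1,\xi)$. Moreover, $D\Phi$ is a smooth function of $(\xi,\Phi,\zeta)$ that vanishes when $\Phi=\zeta=0$.

\subsection{Decomposition of the metric tensor}

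We split derivatives into transversal and tangential parts,
\begin{equation}\label{frame}
t\p_\mu=\ell_\mu n+\bD_\mu,\qquad n:=\ell_0^{-1}t\p_t .
\end{equation}
Then $\bD_0=0$ and $\bD_iu=0$. Near the cone we also have $L_ju=0$, so $L_j=t^{-1}(L_jx^i)\bD_i$. The matrix $t^{-1}L_jx^i$ lies in $\cA'$ and is close to the identity. Away from the cone, $\cA'=\cA$. Therefore
\[
\bD_i\in\cA'Z,\qquad \ell_\mu/\ell_0,\ \ell^\mu/\ell^0\in\cA',\qquad Z\in\cA\bD+\cA\,\sigma n .
\]
From \eqref{frame},
\begin{equation}\label{ginv}
t^2g^{-1}=V\otimes n+n\otimes V+\mathbf q,\qquad\mathbf q:=-g(\ell,\ell)\,n\otimes n+g^{ij}\bD_i\otimes\bD_j .
\end{equation}

Let $\psi^{\mu\nu}=nh^{\mu\nu}$. For a symmetric tensor $\phi^{\mu\nu}$, put
\[
\Gamma[\phi]^{\mu\alpha\beta}=\tfrac12\big(\ell^\mu\phi^{\alpha\beta}-\ell^\alpha\phi^{\mu\beta}-\ell^\beta\phi^{\mu\alpha}\big).
\]
Then $t\Gamma=\Gamma[\psi]+\bar\Gamma$ with $\bar\Gamma\in\cA Zh$, and \eqref{gauge} reads
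\begin{equation}\label{gauge2}
\psi^{\mu\nu}\ell_\nu-\tfrac12(\tr\psi)\ell^\mu\in\cA\,Zh .
\end{equation}
Finally, let
\[
\pi=\mathrm{Id}-(\ell^0)^{-1}\ell\otimes dt\in\cA',\qquad\Pi\phi=\pi\phi\pi^T .
\]
Then $\pi\ell=0$, and $\phi=\Pi\phi+\ell\otimes e+e\otimes\ell$ for some vector $e\in\cA\phi$. We think of $\Pi\phi$ as the good components of $\phi$.

\subsection{Bootstrap assumption}

We call $T\in[4,T^*)$ \emph{admissible} if the constructions above are valid for $t\le T$ and
\begin{equation}\label{BA}
\begin{gathered}
|Z^{\le9}U|+|\sigma|^\kappa|Z^{\le7}Dh|\le\ve_1,\\
\big\|Z^{\le N}\big(U,\ ZU',\ \sigma DU,\ \Ric(V,V)\big)\big\|_{(a)}\le\ve_1,\\
\|Z^{\le N}DU'\|_{(\frac12+a)}+\|\Pi DZ^{\le N}h\|_{(\frac12+\frac a2)}\le\ve_1 .
\end{gathered}
\end{equation}
For $\varrho\in\{1,\ve,\ve_1\}$ we introduce three classes of functions:
\[
\begin{aligned}
F\in\varrho\cG&\quad\text{if}\quad|Z^{\le7}F|\lesssim\varrho&&\text{and}\quad\|Z^{\le N}F\|_{(a)}\lesssim\varrho,\\
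F\in\varrho\cM&\quad\text{if}\quad|Z^{\le7}F|\lesssim\varrho&&\text{and}\quad\|Z^{\le N}F\|_{(\frac12+a)}\lesssim\varrho,\\
F\in\varrho\cB&\quad\text{if}\quad|Z^{\le7}F|\lesssim\varrho|\sigma|^{-\kappa}&&\text{and}\quad\|Z^{\le N}F\|_{(\frac12+a)}\lesssim\varrho.
\end{aligned}
\]
When at most $N+2$ derivatives are distributed over a product, at most one factor receives more than $7$ of them. Hence $\cG$ and $\cM$ are algebras, and $\cG\cB\subset\cB$. For the same reason,
\begin{equation}\label{prod}
F\in\cG\ \text{ and }\ |Z^{\le7}F|\lesssim|\sigma|^{1/2}\quad\Longrightarrow\quad F\cM\subset\cG .
\end{equation}
By \eqref{BA} and the chain rule,
\begin{equation}\label{classes}
\cA\subset\cG,\qquad\cA_0\subset\ve_1\cG,\qquad ZU',\ \sigma DU\in\ve_1\cG,\qquad ZU\in\ve_1\cM,\qquad DU'\in\ve_1\cB .
\end{equation}

\subsection{Bootstrap argument and the proof of Theorem \ref{main}}

Let $T$ be admissible. Propositions \ref{Pvlasov}, \ref{Pmetric}, \ref{Ppoint} and \ref{Pphase}, used in this order, show that \eqref{BA} holds with $C\ve$ in place of $\ve_1$, and that $t^2|\mathbf T|\lesssim\ve$.

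By \eqref{local}, $\Phi=O(\epsilon)$ in $C^{17}$ for $t\le4$, and $T=4$ is admissible. By Lemma \ref{LK}(iv), the coordinate velocity of $V$ is uniformly Lipschitz in $x$. Hence the characteristic flow of \eqref{HJ} stays bi-Lipschitz up to any limit $T_0<T^*$ of admissible times. It is given by the geodesic flow of $g$, so it remains a $C^{18}$ diffeomorphism slightly beyond $T_0$. The left hand sides of \eqref{BA} are continuous in $T$, because the functions involved are bounded and the exponents $d$ are positive. Therefore every $T\in[4,T^*)$ is admissible.

The estimates \eqref{BA} degenerate on the cone. To control the solution there, we apply them also to the rescaled solution $\big(g(2t-1,2x),4f(2t-1,2x,v)\big)$, whose data satisfy \eqref{data} with $C\epsilon$. In the original coordinates, its phase function $u'$ equals $\frac12(1-|x|^2/4)$ on $\{t=1,\ |x|\le2\}$. On the set where $u'\ge0$, this function is nondecreasing along future causal curves.

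Every point with $u\ge-1/100$ is joined to $\{t=1,\ |x|\le3/2\}$ by a causal curve. If $u\ge0$, we follow $V$. If $u<0$, we stay in the level set of $u$, which is timelike by Lemma \ref{Lbeta}. Consequently, at every point with $|x|\le3t$, either $u\le-1/100$ or $u'\ge1/5$. Thus $|\sigma|\gtrsim t^{-2}$ in at least one of the two coordinate systems.

It follows that $h$ is bounded in $C^9$ on bounded time intervals, so $T^*=\infty$. It also follows that $|\p h|\lesssim\ve t^{-1+2\kappa}$. Together with \eqref{local}, this gives \eqref{decay}. Completeness is proved in Lemma \ref{complete}.\qed

\medskip
For the rest of the paper, $T$ is admissible and $\epsilon$ is small.

\section{Estimates of basic quantities}\label{basic}

\begin{lemma}\label{Lbeta}
We have $\beta,\ D\gamma,\ VU\in\ve_1\cG$ and $|Z^{\le8}\beta|\lesssim\ve_1$. Moreover,
\[
g(\ell,\ell)\in-2\sigma(1+\ve_1\cG),\qquad V\in\p_s+\ve_1\cG Z .
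\]
\end{lemma}

\begin{proof}
Away from the cone this follows from \eqref{classes}. Near the cone, $Vs=\ell^0$ and $V\sigma=2\sigma(1-\ell^0)-\gamma$. Since $\omega=x/|x|$ and $\ell^\mu/\ell^0\in\cA'$, we obtain
\begin{equation}\label{VL}
V=\ell^0L+\big(2(1-\ell^0)-\beta\big)\sigma\p_\sigma,\qquad L=\p_s+\sum b_{ij}\Omega_{ij},\quad b_{ij}\in\cA'\cap\cA_0 .
\end{equation}
Next we differentiate $t^2\gamma=g^{\alpha\beta}V_\alpha V_\beta+2u$ and use $V_\mu=\eta_{\mu\nu}x^\nu-t\zeta_\mu$. This gives, everywhere,
\begin{equation}\label{zeta}
V\zeta_\mu+\ell^0\zeta_\mu+\frac{\p_\mu(t^2\gamma)}{2t}=\tfrac12t\p_\mu h^{\alpha\beta}\ell_\alpha\ell_\beta+(\eta-g)_{\mu\nu}\ell^\nu\ \in\ (\cA+\beta\cA)Z^{\le1}h .
\end{equation}
The inclusion uses \eqref{gauge2} and $g(\ell,\ell)\in\sigma(\beta+\cA)$.

In the interior $\gamma=0$, so \eqref{zeta} gives $V\zeta\in\ve_1\cG$. By \eqref{VL} and \eqref{classes}, $L\p_\sigma\Phi\in\ve_1\cG$ there.

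In the exterior, by \eqref{reflect}, $\p_\sigma\Phi$ is a combination of the functions $(\p_\sigma\Phi)(-\sigma/j)$ for $|\sigma|\le1/8$. Applying $L$ to one of them gives
\[
(L\p_\sigma\Phi)(-\sigma/j)+\sum\big(b_{kl}(\sigma)-b_{kl}(-\sigma/j)\big)(\Omega_{kl}\p_\sigma\Phi)(-\sigma/j).
\]
Since $\p_\sigma b_{kl}\in\cB$, the difference in parentheses and its $Z$ derivatives up to order $7$ are $O(|\sigma|^{1-\kappa})$. The last factor lies in $\ve_1\cM$. By \eqref{prod}, the whole expression lies in $\ve_1\cG$. The other components of $U$ are controlled by $U'$. Hence $LU\in\ve_1\cG$ on both sides of the cone.

Now \eqref{VL} and \eqref{zeta} give $D\gamma=F_1+\beta F_2$, where $F_i\in\ve_1\cG$ and $|Z^{\le8}F_i|\lesssim\ve_1$. On the other hand,
\[
\beta(\sigma)=\int_0^1(\p_\sigma\gamma)(\vartheta\sigma)\,d\vartheta .
\]
Dilation by $\vartheta$ commutes with $\p_s,\sigma\p_\sigma,\Omega_{ij}$, and it has norm $O(\vartheta^{-a})$ for $\|\cdot\|_{(a)}$. Thus the norms of $\beta$ are bounded by those of $D\gamma$. They are finite, so the term $\beta F_2$ can be absorbed. The remaining claims follow from \eqref{VL}.
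\end{proof}

Define
\[
A^\mu{}_\nu=V^\alpha\Gamma^\mu_{\alpha\nu},\qquad K_{\mu\nu}=\nabla_\mu V_\nu-g_{\mu\nu},\qquad\theta=\tr K,\qquad\bar V=V/\ell^0 .
\]
The tensor $K$ is symmetric, and $KV=\frac12\nabla(t^2\gamma)$. This identity and its divergence give
\begin{gather}
K\ell\in\tfrac12(n\gamma)\ell+\cA Z^{\le1}\gamma,\label{Kl}\\
V\theta+\theta+K\cdot K+\Ric(V,V)=\tfrac12\Box_g(t^2\gamma).\label{Ray}
\end{gather}
In the interior, \eqref{Ray} is the Raychaudhuri equation.

\begin{lemma}\label{LK}
The following statements hold.
\begin{enumerate}
\item[(i)] $t^2\Box_g\in2Vn-g(\ell,\ell)n^2+g^{ij}\bD_i\bD_j+\cG D$, and $t^2(\Box_g-\Box_0)\in\ve_1\cG\,DZ^{\le1}$.
\item[(ii)] $A\in\cG Zh\subset\ve_1\cG$.
\item[(iii)] $K=k_0\,\ell\otimes\ell+K'$ with $K'\in\ve_1\cM$. The functions $\sigma k_0$, $t^{-2}K(\bD_i,\bD_j)$ and $\theta$ lie in $\ve_1\cG$.
\item[(iv)] $|\nabla\bar V-\mathrm{Id}|+|\p\bar V-\mathrm{Id}|\lesssim\ve_1$.
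\end{enumerate}
\end{lemma}

\begin{proof}
(i) Contract \eqref{ginv} with $\p^2\phi$, and use
\begin{equation}\label{hess}
\p^2\phi(Y_1,Y_2)=Y_1Y_2\phi-(Y_1Y_2x^\mu)\p_\mu\phi .
\end{equation}
Coefficients are differentiated only in the combinations $V\cA$, $\sigma D\cA$ and $Z\cA'$. This remains true when we expand the operators in $D$ and $Z$. By Lemma \ref{Lbeta} and \eqref{classes}, each such combination differs from its flat value by an element of $\ve_1\cG$.

(ii) We have $2\Gamma[\psi]^{\mu\alpha\beta}\ell_\alpha=\ell^\mu(\psi\ell)^\beta-\ell^\beta(\psi\ell)^\mu-g(\ell,\ell)\psi^{\mu\beta}$. Now use \eqref{gauge2}.

(iii) We have $K_{\mu\nu}=-\p_\mu\p_\nu\varphi-\Gamma^\alpha_{\mu\nu}V_\alpha+(\eta-g)_{\mu\nu}$. By \eqref{gauge2},
\[
\Gamma^\alpha_{\mu\nu}V_\alpha\in-\tfrac12(\tr\psi)\ell_\mu\ell_\nu+\cG Zh .
\]
Take $k_0=t^{-2}K(n,n)$. The claims on $K$ then follow from \eqref{frame}, \eqref{hess} and \eqref{classes}. By \eqref{gauge},
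\begin{equation}\label{theta}
\theta=\eta_{\mu\nu}h^{\mu\nu}-\Box_g(t^2\Phi).
\end{equation}
This lies in $\ve_1\cG$ by (i) and Lemma \ref{Lbeta}.

(iv) Since $\pi\ell=0$, we have $\pi\nabla\bar V=(\ell^0)^{-1}\pi(\mathrm{Id}+K')$. Since $\bar V^0=t$, we have $\nabla_\mu\bar V^0=\delta^0_\mu+A^0{}_\mu/\ell^0$. These two identities bound $\nabla\bar V-\mathrm{Id}$. Finally, $\nabla\bar V-\p\bar V=A/\ell^0$.
\end{proof}

We next describe the null structure. Let $Q^{\mu\nu}=2t^2\Gamma^\mu\cdot\Gamma^\nu$. Its linearization with respect to $\psi$ is
\begin{equation}\label{Qlin}
\begin{aligned}
(\cQ\phi)^{\mu\nu}&:=2\Gamma[\phi]^\mu\cdot t\Gamma^\nu+2\Gamma[\phi]^\nu\cdot t\Gamma^\mu\\
&\phantom{:}=\ell^\mu(\phi\cdot t\Gamma^\nu)+\ell^\nu(\phi\cdot t\Gamma^\mu)-2(A\phi+\phi A^T)^{\mu\nu}.
\end{aligned}
\end{equation}

\begin{lemma}\label{Lnull}
For every symmetric tensor $\phi$,
\begin{align}
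\cQ\phi&\in\cA\,Dh\,\Pi\phi+\ve_1\cG\,\phi,\label{n1}\\
\Pi\cQ\phi+2(V\Pi)\phi&\in\ve_1\cG\,\Pi\phi+\cA\,(Z^{\le1}\gamma)\,\phi .\label{n2}
\end{align}
Moreover,
\begin{equation}\label{n3}
Q\in\cA\,\Pi\psi\,\Pi\psi+\ve_1\cG\,Dh,\qquad\Pi(Q-\cQ\psi)\in\cA\,Zh\,Zh+\sigma\cG\,\psi\,\psi .
\end{equation}
\end{lemma}

\begin{proof}
For \eqref{n1}, write $\phi=\Pi\phi+\ell\otimes e+e\otimes\ell$ and note that $(\ell\otimes e)\cdot t\Gamma^\nu=(Ae)^\nu$.

For \eqref{n2}, we have $\Pi\cQ\phi=-2\Pi(A\phi+\phi A^T)$ by \eqref{Qlin}. Also $V\pi=\pi A-A\pi+\nabla_V\pi$. The contribution of $\pi A$ to $2(V\Pi)\phi$ cancels $\Pi\cQ\phi$, and the contribution of $A\pi$ has the required form. Finally, $\nabla_V\pi\in\ve_1\cG$, and $(\nabla_V\pi)\ell=-\pi\nabla_V\ell=-\pi K\ell$. By \eqref{Kl},
\[
\nabla_V\pi\in(\nabla_V\pi)\pi+\cA Z^{\le1}\gamma .
\]
This proves \eqref{n2}.

For the first part of \eqref{n3}, note that $\Gamma[\ell\otimes e+e\otimes\ell]^\mu=-e^\mu\ell\otimes\ell$. Hence
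\[
t\Gamma^\mu+e^\mu\ell\otimes\ell=\Gamma[\Pi\psi]^\mu+\bar\Gamma^\mu,\qquad e\in\cA\psi .
\]
Contract this identity with itself, and use $(\ell\otimes\ell)\cdot t\Gamma^\nu=(A\ell)^\nu$ and $\sigma\psi\in\cA Zh$.

For the second part, $Q-\cQ\psi=2\bar\Gamma\cdot\bar\Gamma-2\Gamma[\psi]\cdot\Gamma[\psi]$. A direct computation gives
\[
2\Pi\big(\Gamma[\psi]\cdot\Gamma[\psi]\big)=g(\ell,\ell)\Pi(\psi^2)+(\pi\psi\ell)\otimes(\pi\psi\ell),
\]
and $\pi\psi\ell\in\cA Zh$ by \eqref{gauge2}.
\end{proof}

\section{Energy estimate of the perturbed metric part}\label{metric}

In this section and the next one, we use the bounds on $\mathbf T$ from Proposition \ref{Pvlasov}.

\begin{proposition}\label{Pmetric}
Under the bootstrap assumption \eqref{BA},
\[
\|Z^{\le N}h\|_{(0)}+\|Z^{\le N+1}h\|_{(a)}+\|DZ^{\le N}h\|_{(\frac12+a)}+\|\Pi DZ^{\le N}h\|_{(\frac12+\frac a2)}\lesssim\ve .
\]
In particular, $|Z^{\le10}h|\lesssim\ve$.
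\end{proposition}

The proof is given in subsection \ref{proofmetric}. It rests on the following linear estimate.

\subsection{A weighted estimate for the wave equation}

\begin{lemma}\label{Lwave}
Let $d\in\{a/2,a\}$. Suppose that $\phi\in C^2$, that $|D^{\le1}\phi|\lesssim\ve$ on $\{t\le3\}\cup\{|\xi|\ge3\}$, and that $\|t^2\Box_g\phi\|_{(\frac12+d)}\lesssim\ve$. Then
\[
\|\phi\|_{(0)}+\|Z\phi\|_{(d)}+\|D\phi\|_{(\frac12+d)}\lesssim\ve .
\]
\end{lemma}

\begin{proof}
After a cutoff, we may assume that $\phi=0$ for $t\le2$ and for $|\xi|\ge4$. Split $t^2\Box_g\phi=\sum_\lambda F_\lambda$ according to the boxes $B_{R,\lambda}$. Let $\phi_\lambda$ solve $t^2\Box_g\phi_\lambda=F_\lambda$ with zero data. Fix $R\le T$. Then
\[
E_\lambda:=\int_{t\le R}F_\lambda^2\,t^{1/2}ds\,d\xi\lesssim R^{1/2}\ve(R)^2\lambda^{-2d}.
\]
We claim that, for all dyadic $\lambda,\lambda'$,
\begin{equation}\label{claim}
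R^{1/2}\int_{B_{R,\lambda'}}\Big(|D\phi_\lambda|^2+\frac{|Z\phi_\lambda|^2}{\lambda'}\Big)ds\,d\xi\lesssim\min\big\{1,(\lambda/\lambda')^{1/2}\big\}E_\lambda .
\end{equation}
Since $0<d<1/4$, summing the square roots over $\lambda$ gives the bounds on $D\phi$ and $Z\phi$. The bound on $\phi$ follows by radial integration from $|\xi|=4$, together with Poincar\'e's inequality on $\{\sigma\ge1/8\}$.

To prove \eqref{claim}, we drop the index $\lambda$ from $\phi,F,E$. In this proof $\sigma$ stands for $u/t^2$, which changes nothing near the cone. Put $\mathsf N=-t\nabla t$, so that $t^2\nabla\sigma=2\sigma\mathsf N-V$. Let $\mathsf T=d\phi\otimes d\phi-\frac12g(d\phi,d\phi)g$. By \eqref{ginv},
\begin{equation}\label{flux}
\mathsf T(V,t\p_t)=\tfrac12|\ell_0|\big(g^{ij}\bD_i\phi\,\bD_j\phi-g(\ell,\ell)(n\phi)^2\big).
\end{equation}

\noindent$\bullet$\quad\textbf{Step 1: the multiplier $\p_t$.}
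Let $w=t^{-1/2}e^{-p(\sigma)}$, where $p(0)=0$ and
\[
p'=c_0\big(\lambda'^{-1}\mathbf 1_{|\sigma|\le\lambda'}+|\sigma|^{-1/2}\big).
\]
The function $p$ is bounded, and $t^2\nabla w=w\big((\frac12-2\sigma p')\mathsf N+p'V\big)$. For a small fixed $c_0>0$, \eqref{flux} gives
\[
\mathsf T(\p_t,\nabla w)\gtrsim t^{-3}w\big(|D\phi|^2+p'|Z\phi|^2\big).
\]
By \eqref{frame} and \eqref{gauge2}, the deformation term satisfies
\[
|\mathsf T\cdot\nabla\p_t|=\frac{|\ell_0|}{2t}\big|(\psi-\tfrac12g^{-1}\tr\psi)(d\phi,d\phi)\big|\lesssim\ve_1t^{-3}\big(|D\phi|^2+|\sigma|^{-\kappa}|Z\phi|^2\big),
\]
so it can be absorbed. The divergence theorem for $w\mathsf T(\p_t,\cdot)$ yields
\begin{equation}\label{E0}
R^{1/2}\int_{t=R}|D\phi|^2d\xi+\int_{t\le R}\big(|D\phi|^2+\lambda'^{-1}\mathbf 1_{|\sigma|\le\lambda'}|Z^{\le1}\phi|^2\big)t^{1/2}ds\,d\xi\lesssim E .
\end{equation}
Here the undifferentiated term has been added by radial integration. This proves \eqref{claim} when $\lambda'\lesssim\lambda$.

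\noindent$\bullet$\quad\textbf{Step 2: the multiplier $\bar V$.}
We may now assume that $\lambda$ is small. For $\sigma<0$, Lemma \ref{Lbeta} shows that $2\sigma\mathsf N-V$ is timelike and past directed. Hence $\phi$ is supported in $\{\sigma\ge-\lambda\}$. On this set, $\varsigma:=\sigma+2\lambda$ is comparable to $|\sigma|+\lambda$.

Let $\tilde g=t^{-2}g$ and $\tilde\phi=t\phi$. Since $\Box_gt=0$,
\[
\Box_{\tilde g}\tilde\phi-2\tilde\phi=tF-2h^{00}\tilde\phi .
\]
We use the current $w\tilde{\mathsf T}(\bar V,\cdot)$ of the metric $\tilde g$, whose volume form is comparable to $ds\,d\xi$. Here
\[
\tilde{\mathsf T}=d\tilde\phi\otimes d\tilde\phi-\tfrac12\big(\tilde g(d\tilde\phi,d\tilde\phi)+2\tilde\phi^2\big)\tilde g,\qquad w=t^{-3/2}\varsigma^{-1/2}.
\]
The $\tilde g$-gradient of $w$ is $wY$, where $Y=(\frac32-\sigma/\varsigma)\mathsf N+V/(2\varsigma)$ and $|\sigma/\varsigma|\le1$. Put
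\[
H=\varsigma^{-1}|V\tilde\phi|^2+|Z^{\le1}\tilde\phi|^2+\varsigma|D\tilde\phi|^2,\qquad H_0=\mathbf 1_{|\sigma|\le\lambda}\big(|Z^{\le1}\tilde\phi|^2+\lambda|D\tilde\phi|^2\big).
\]
By \eqref{ginv},
\begin{equation}\label{lag}
|\tilde g(d\tilde\phi,d\tilde\phi)|\lesssim|V\tilde\phi||D\tilde\phi|+|Z\tilde\phi|^2+|\sigma||D\tilde\phi|^2\lesssim H .
\end{equation}

We first check that $\tilde{\mathsf T}(\bar V,Y)\ge cH-CH_0$. For $\sigma\ge\lambda$, the vector $V$ is timelike. The bound then follows from \eqref{flux}, the dominant energy condition and $\tilde{\mathsf T}(V,V)\ge\frac12|V\tilde\phi|^2$. For $|\sigma|\le\lambda$, it follows from \eqref{lag}, which gives
\[
|\tilde{\mathsf T}(V,\mathsf N)|+\lambda^{-1}\big|\tilde{\mathsf T}(V,V)-|V\tilde\phi|^2\big|\lesssim|V\tilde\phi||D\tilde\phi|+H_0 .
\]

Next, since $\bar Vt=t$, we have $\frac12\mathcal L_{\bar V}\tilde g=t^{-2}\mathsf k$, where $\mathsf k$ is the symmetric part of $\nabla\bar V-g$. By Lemma \ref{LK}(iv), $|\mathsf k|\lesssim\ve_1$. Since $g(\ell,\bD_i)=0$, \eqref{Kl} gives
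\[
\mathsf k(\ell,\bD_i)=(\ell^0)^{-1}K(\ell,\bD_i)+\tfrac12t\,g(\ell,\ell)\bD_i(1/\ell^0)=O(\ve_1t|\sigma|).
\]
Thus $\mathsf k\ell=O(\ve_1)\ell+O(\ve_1|\sigma|)$. By \eqref{frame} and \eqref{lag}, the deformation term is $O(\ve_1wH)$. The same bound holds for the contribution of $h^{00}\tilde\phi$.

It remains to bound three terms. First, $\int wH_0\,ds\,d\xi\lesssim\lambda^{1/2}E$ by \eqref{E0} with $\lambda'=\lambda$. Second, $V+C\lambda t\p_t$ is causal on the support of $\phi$, so the boundary term at $t=R$ is at least $-C\lambda^{1/2}E$, again by \eqref{E0}. Third, $\varsigma\lesssim\lambda$ on the support of $F$, so the source contributes at most $C(\lambda^{1/2}E)^{1/2}(\int wH\,ds\,d\xi)^{1/2}$. We conclude that
\[
\int_{t\le R}wH\,ds\,d\xi\lesssim\lambda^{1/2}E .
\]
This gives \eqref{claim} for $\lambda'\ge\lambda$.
\end{proof}

\subsection{Proof of Proposition \ref{Pmetric}}\label{proofmetric}

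We interpolate on each box between the pointwise bound and the top order bound on $Dh$ in \eqref{BA}. Since $\frac{12}{13}(\frac12+a)+\frac\kappa{13}\le\frac12-\kappa$, we get
\begin{equation}\label{interp}
\|Z^{\le N-1}Dh\|_{(\frac12-\kappa)}\lesssim\ve_1 .
\end{equation}
Let $\phi_I=Z^Ih$, where $|I|\le N$ and $Z\in\{\p_s,L_i\}$. We claim that
\begin{equation}\label{comm}
t^2\Box_g\phi_I=\cQ(n\phi_I)+\sum_{|J|=N}b_{IJ}D\phi_J+E_I,\qquad|b_{IJ}|\lesssim\ve_1,\quad\|E_I\|_{(\frac12)}\lesssim\ve,
\end{equation}
where the $b_{IJ}$ are scalars.

To see this, commute \eqref{reduced} with $Z^I$. The flat commutators produce only terms with fewer than $|I|$ derivatives of $Q+2t^2\Ric$. By Lemma \ref{LK}(i), the other commutators have the form $(Z^{J'}b)D\phi_J$, where $b\in\ve_1\cG$, $|J|,|J'|\le N$ and $|J|+|J'|\le N+1$. Those with $|J|=N$ form the sum in \eqref{comm}. The rest belong to $E_I$, by \eqref{interp} if $|J'|\le7$ and by the pointwise bound on $D\phi_J$ otherwise.

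We have $Q\in\cA\,Dh\,Dh$. For the same reasons, all terms of $Z^IQ$ belong to $E_I$, except those containing $D\phi_I$ with $|I|=N$. By \eqref{frame}, these add up to $\cQ(n\phi_I)+O(|Dh||Z\phi_I|)$, and the last term belongs to $E_I$. If $|I|<N$, then $\cQ(n\phi_I)$ itself obeys the bound for $E_I$. The matter terms are bounded by Proposition \ref{Pvlasov}. This proves \eqref{comm}.

By \eqref{n1}, $|\cQ(n\phi_I)|\lesssim\ve_1|\sigma|^{-\kappa}|\Pi D\phi_I|+\ve_1|D\phi_I|$. Since $\kappa\le a/2$, \eqref{BA} gives $\|t^2\Box_g\phi_I\|_{(\frac12+a)}\lesssim\ve$. Lemma \ref{Lwave} with $d=a$ proves the first three bounds of the proposition.

For the last bound, note that $|DZ^{\le1}\Pi|\lesssim|\sigma|^{-\kappa}$, because $\Pi\in\cA'$. By \eqref{ginv} and Lemma \ref{LK}(i),
\[
t^2\Box_g(\Pi\phi_I)=\Pi\,t^2\Box_g\phi_I+2(V\Pi)n\phi_I+O\big(|\sigma|^{-\kappa}|Z^{\le1}\phi_I|\big).
\]
We insert \eqref{comm}, and we use \eqref{n2} and $|Z^{\le1}\gamma|\lesssim|\sigma|$. This gives
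\[
|t^2\Box_g(\Pi\phi_I)|\lesssim\ve_1|\Pi DZ^{\le N}h|+|E_I|+|\sigma|^{-\kappa}|Z^{\le1}\phi_I| .
\]
By \eqref{BA} and the bounds already proved, the right hand side is $O(\ve)$ in $\|\cdot\|_{(\frac12+\frac a2)}$. Lemma \ref{Lwave} with $d=a/2$ bounds $D(\Pi\phi_I)$, and hence $\Pi D\phi_I$.\qed

\section{Pointwise estimate of the metric and estimate of the phase function}\label{point}

\subsection{The transversal derivative of the metric}

We integrate along outgoing characteristics, as in \cite{LR}.

\begin{proposition}\label{Ppoint}
Under the bootstrap assumption \eqref{BA}, $|Z^{\le7}Dh|\lesssim\ve|\sigma|^{-\kappa}$.
\end{proposition}

\begin{proof}
By Proposition \ref{Pmetric}, it suffices to estimate $\psi$ for $|\sigma|\le1/8$. We write $F\approx F'$ if $|Z^{\le7}(F-F')|\lesssim\ve$. Let $\mathbf L=V-\frac12g(\ell,\ell)n$. By Lemma \ref{LK}(i),
\[
t^2\Box_gh\in2\mathbf L\psi+b\psi+\cG Z^{\le2}h
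\]
for a scalar $b\in\cG$. The flat value of $n$ lies in $-\p_\sigma+\cZ$. Comparison with \eqref{flat} shows that the flat value of $b$ vanishes on the cone, so we may take $b\in\ve_1\cG$.

We have $\cG Z^{\le2}h\approx0$ and $t^2\Ric\approx0$. The terms $\sigma\psi\psi$, $\sigma(n\Pi)\psi$ and $(Z^{\le1}\gamma)\psi$ are also $\approx0$. Hence \eqref{reduced}, \eqref{n2} and \eqref{n3} give
\[
\mathbf L(\Pi\psi)\approx\ve_1\cG\,\Pi\psi,\qquad\mathbf L\psi\approx\ve_1\cG\,\psi+\cA\,\Pi\psi\,\Pi\psi .
\]
Moreover, $\mathbf L\in\p_s-\sigma\p_\sigma+\ve_1\cG Z+\sigma\cZ$. The last part contributes terms $\approx0$, and we discard it.

The fields $\p_s,\sigma\p_\sigma,\Omega_{ij}$ commute with $\p_s-\sigma\p_\sigma$. Also $\mathbf L\log|\sigma|=-1+O(\ve_1)$ and $\delta\le\kappa/10$. Therefore the quantities
\[
m_1=\ve^{-1}|\sigma|^{\kappa/2}|Z^{\le7}\Pi\psi|,\qquad m_2=\ve^{-1}|\sigma|^\kappa|Z^{\le7}\psi|
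\]
satisfy
\[
\mathbf Lm_1+\tfrac\kappa4m_1\lesssim1,\qquad\mathbf Lm_2+\tfrac\kappa4m_2\lesssim1+m_1^2 .
\]
Every backward integral curve of $\mathbf L$ reaches $\{t\le3\}$ or $\{|\sigma|=1/8\}$, where $m_1+m_2\lesssim1$. Hence $m_1\lesssim1$, and then $m_2\lesssim1$.
\end{proof}

\subsection{The phase function}

\begin{proposition}\label{Pphase}
Under the bootstrap assumption \eqref{BA}, $|Z^{\le9}D^{\le1}\Phi|\lesssim\ve$ and
\[
\big\|Z^{\le N}\big(D^{\le1}\Phi,\ Z^{\le2}\Phi,\ \sigma D^2\Phi\big)\big\|_{(a)}+\|Z^{\le N}DZ\Phi\|_{(\frac12+a)}\lesssim\ve .
\]
\end{proposition}

\begin{proof}
The extension \eqref{reflect} preserves these bounds. So we work in the interior, where $\gamma=0$ and $V\in\p_s+\cA_0Z$. We write $F\equiv0$ if $\|Z^{\le N}F\|_{(a)}\lesssim\ve$.

\noindent$\bullet$\quad\textbf{Step 1: transport estimates.}
We have $|Vs-1|+|V\log\sigma|+|\operatorname{div}V|\lesssim\epsilon^{1/2}$, where the divergence refers to $ds\,d\xi$. Hence composition with the backward flow of $V$ for time $\tau$ has norm $O(e^{\tau/2})$, both for $\|\ve^{-1}\cdot\|_{(a)}$ and for $\sup|\ve^{-1}\cdot|$.

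Let $F\in\ve_1\cG$, and suppose that $|Z^{\le N}F|\lesssim\ve$ for $t\le4$. Then $[V,Z^I]F=O(\ve_1^2)$ in $\|\cdot\|_{(a)}$ for $|I|\le N$. By Duhamel's formula, for $j=1,2$,
\begin{equation}\label{duh}
(V+j)F\equiv0\quad\Longrightarrow\quad F\equiv0 .
\end{equation}
If $|Z^{\le9}F|\lesssim\ve_1$, the same implication holds for the bound $|Z^{\le9}\cdot|\lesssim\ve$.

By \eqref{zeta}, $(V+1)\zeta\in\cA Z^{\le1}h+\cA_0\zeta$. We also have $(V+2)\Phi\in\cA\zeta+\cA_0\Phi$. Proposition \ref{Pmetric} and \eqref{duh} now give the pointwise bound of the proposition, as well as
\begin{equation}\label{first}
D^{\le1}\Phi\equiv0,\qquad VD^{\le1}\Phi\equiv0 .
\end{equation}

Since $KV=0$, \eqref{ginv} shows that $t^4K\cdot K$ is the contraction of $K\otimes K$ with $\mathbf q\otimes\mathbf q$. With coefficients in $\cA$, its terms are
\begin{equation}\label{qq}
K(\bD,\bD)K(\bD,\bD),\qquad\sigma K(n,\bD)K(n,\bD),\qquad\sigma^2K(n,n)^2 .
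\end{equation}
By Lemma \ref{LK}(iii) and \eqref{prod}, $K\cdot K\equiv0$. By Proposition \ref{Pvlasov}, $\Ric(V,V)\equiv0$. So \eqref{Ray} and \eqref{duh} give $\theta\equiv0$. Then \eqref{theta} gives $t^2\Box_g\Phi\equiv0$.

\noindent$\bullet$\quad\textbf{Step 2: the elliptic estimate.}
Since $\p_s\in V+\cA_0Z$, \eqref{first} and \eqref{classes} imply
\begin{equation}\label{sder}
\p_sZ\Phi\equiv0,\qquad\sigma\p_sD\Phi\equiv0,\qquad\|Z^{\le N}\p_sD\Phi\|_{(\frac12+a)}\lesssim\ve .
\end{equation}
By Lemma \ref{LK}(i) and Step 1, $-g(\ell,\ell)n^2\Phi+g^{ij}\bD_i\bD_j\Phi\equiv0$. Because $\sigma D^2\Phi$ and $Z^2\Phi$ lie in $\ve_1\cG$, we may replace the coefficients by their flat values. After removing the $\p_s$ derivatives with \eqref{sder}, we find
\[
(\delta^{ij}-\xi^i\xi^j)\p_{\xi^i}\p_{\xi^j}\Phi\equiv0 .
\]
Away from the cone, the conclusion follows from interior elliptic regularity. Near the cone, the equation becomes
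\[
\mathcal E\Phi\equiv0,\qquad\mathcal E=B\p_\sigma^2+\Delta_\omega,\qquad B=2\sigma(1-2\sigma)^2 .
\]
Let $\chi_\lambda(\sigma)$ be a cutoff to $\sigma\sim\lambda$. At fixed $s$, integration by parts with respect to $d\sigma\,d\omega$ gives
\[
\int\chi_\lambda^2|\mathcal E\phi|^2=\int\chi_\lambda^2\big(|B\p_\sigma^2\phi|^2+2B|\nabla_\omega\p_\sigma\phi|^2+|\Delta_\omega\phi|^2\big)-2\int(\chi_\lambda^2B)'\,\p_\sigma\phi\,\Delta_\omega\phi .
\]
Since $|(\chi_\lambda^2B)'|\lesssim\chi_\lambda$, we obtain
\[
\|\sigma\p_\sigma^2\phi\|_{(a)}+\|\nabla_\omega^2\phi\|_{(a)}+\|\nabla_\omega\p_\sigma\phi\|_{(\frac12+a)}\lesssim\|\mathcal E\phi\|_{(a)}+\|D\phi\|_{(a)} .
\]
We apply this to $\phi=Z^I\Phi$, by induction on $|I|\le N$. The fields $\p_s$ and $\Omega_{ij}$ commute with $\mathcal E$. The commutator $[\sigma\p_\sigma,\mathcal E]$ is a smooth multiple of $\sigma\p_\sigma^2$, so it is controlled by the induction hypothesis. Together with \eqref{sder}, this proves the proposition.
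\end{proof}

\section{Energy estimate for the Vlasov part}\label{vlasov}

\begin{proposition}\label{Pvlasov}
Under the bootstrap assumption \eqref{BA},
\[
|Z^{\le7}(t^2\mathbf T)|\lesssim\ve,\qquad\|Z^{\le N}(t^2\mathbf T)\|_{(\frac12)}+\|Z^{\le N}\Ric(V,V)\|_{(a)}\lesssim\ve .
\]
\end{proposition}

The proof is given in subsection \ref{proofvlasov}.

\subsection{Variables on the phase space}

Let $e_0$ be the future unit normal to the slices of constant $t$. Let $e_1,e_2,e_3$ be obtained from $\p_1,\p_2,\p_3$ by the Gram-Schmidt process. Hats denote components in this frame. We write
\[
v=v^{\hat0}\mathbf w,\qquad\mathbf w=e_0+w^ie_i,\quad|w|<1,\qquad V=V^{\hat0}(e_0+\bw^ie_i),
\]
and we set
\[
z=w-\bw,\qquad\rho=|z|,\qquad m=\frac{1-|w|^2}2,\qquad\bs=\frac{1-|\bw|^2}2,\qquad\mu=m+\frac{\rho^2}2 .
\]
Then $\bw\cdot z=\bs-\mu$ and $1-w\cdot\bw=\mu+\bs$. Therefore
\begin{equation}\label{Tw}
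\mathbf T=\int f\,\mathbf w\otimes\mathbf w\,\frac{dw}{(2m)^3},\qquad\Ric(V,V)=(V^{\hat0})^2\int f\big((\mu+\bs)^2-2\bs m\big)\frac{dw}{(2m)^3}.
\end{equation}

We have $\bw-\xi\in\cA'\cap\cA_0$, and $\bs\in\sigma(1+\ve_1\cG)$ by Lemma \ref{Lbeta}. In the variables $(\sigma,\omega)$, the diagonal blocks of the differential of $\xi\mapsto\bw$ are $\mathrm{Id}+O(\ve_1)$. The off-diagonal blocks are $O(\ve_1|\sigma|)$ and $O(\ve_1|\sigma|^{-\kappa})$. So this map has Jacobian $1+O(\ve_1)$ and is close to the identity. It is therefore a diffeomorphism onto its image, and we use $(s,\bw,w)$ as coordinates on the phase space.

Let $\bar Z$ denote the fields $Z$ with $\xi$ replaced by $\bw$. On each box, in the coordinates $(s,\log|\sigma|,\omega)$, the change of variables differs from the identity by an element of $\ve_1\cG$. The chain rule gives, for $j\le N$,
\begin{equation}\label{chain}
|\bar Z^{\le j}F|\lesssim|Z^{\le j}F|+\mathbf 1_{j\ge8}\,\mathbf g\,|Z^{\le7}F|,\qquad\|\mathbf g\|_{(a)}\lesssim1 .
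\end{equation}
The same holds with $Z$ and $\bar Z$ exchanged.

\subsection{Vector fields for the Vlasov equation}

In this subsection, $\p_k$ and $\Lambda_k$ refer to the variable $\bw$. The free transport operator is
\[
X_0=\p_s+z\cdot\p_{\bw},\qquad X_0z=-z,\quad X_0m=0,\quad X_0\bs=\mu-\bs .
\]
A matrix $M\in so(1,3)$ acts projectively on velocities. Let $\hat\Lambda_M$ be the generator of its simultaneous action on $\bw$ and $w$. For a boost, this is
\[
\hat\Lambda_i=\Lambda_i+(\delta^{ij}-w^iw^j)\p_{w^j}.
\]
We use the family $\cW=\cW_1\cup\cW_2$, where $M$ runs over a basis and
\[
\cW_1=\{\p_s,\ W_{ijk}\},\qquad W_{ijk}=z_iz_j\big(\p_k+\mu^{-1}\bw_kX_0\big),\qquad\cW_2=\{\hat\Lambda_M,\ z_i\Lambda_j\}.
\]
Let $\cS$ be the algebra of functions $c(\bw,w,z,m)$ that are smooth for $z\ne0$, $m>0$, and remain bounded under all words in $\p_{\bw}$, $\p_w$, $z_i\p_{z_j}$ and $m\p_m$. For example, $z_iz_j/\mu\in\cS$.

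\begin{lemma}\label{LW}
Let $W,W'\in\cW$.
\begin{enumerate}
\item[(i)] $X_0$ and $W$ preserve $\cS$. The functions $W\rho/\rho$, $Wm/m$, $W\mu/\mu$, $W\bs/\bs$ and $\operatorname{div}W$ lie in $\cS$. On functions of $(s,\bw)$, $W$ acts as an element of $\cS\bar Z$.
\item[(ii)] Modulo $\cS X_0$, we have $[X_0,\p_s]=0$, $[X_0,W_{ijk}]=-W_{ijk}$ and $[X_0,\cW_2]\subset\cS\cW_1$.
\item[(iii)] $[W,W']\in\cS\cW+\cS X_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The projective action preserves the unit sphere, and $\hat\Lambda_M$ is tangent to $\{z=0\}$. Hence all the fields map $z$ into $\sum_j z_j\cS$ and $m$ into $m\cS$. Moreover, $W_{ijk}\bs=-\mu^{-1}z_iz_j\bw_k\bs$. The last assertion follows from \eqref{split}.

(ii) Rotations commute with $X_0$. A direct computation gives
\[
[X_0,z_iz_j\p_k]=-z_iz_j\p_k,\qquad[X_0,\hat\Lambda_i]=z_iz_k\p_k,\qquad[X_0,z_i\Lambda_j]=-z_i(z_j\bw_k+\bw_jz_k)\p_k .
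\]

(iii) The module $\cS\cW+\cS X_0$ is generated by $X_0$, $\p_s$, $\hat\Lambda_M$, $z_i\Lambda_j$ and $z_iz_j\p_k$. These fields preserve $\cS$. The brackets with $X_0$ were computed in (ii), and the $\hat\Lambda_M$ form a Lie algebra. A bracket of $z_i\Lambda_j$ with an element of $\cW_2$ is a polynomial field in the $\bw$ directions, with one factor $z$ multiplying a field tangent to $\{\bs=0\}$. All remaining nonzero brackets are polynomial fields in the $\bw$ directions with two factors $z$.
\end{proof}

\begin{lemma}\label{LX}
The Vlasov equation reads $Xf=0$, where $X$ projects to the spacetime vector $V^{\hat0}\mathbf w$ and
\[
X=(1+b_0)X_0+\sum_{W\in\cW}b_WW,\qquad b_0,b_W\in\cS\Big(\ve_1\cM+\rho\,\ve_1\cB+\frac{\cA Z^{\le1}\gamma}{\mu+|\bs|}\Big).
\]
The coefficient $b_0$ contains no term of the second type.
\end{lemma}

\begin{proof}
Let $\varpi$ be the connection form of the frame, and identify $z$ with the vector $z^ie_i$. For a vector $Y$, put $(PY)^i=Y^{\hat i}-\bw^iY^{\hat0}$. Then $PV=0$ and $P\mathbf w=z$. Along a geodesic with tangent $\mathbf w$, the vector $v$ is parallel and $\nabla_{\mathbf w}V=\mathbf w+K\mathbf w$. Writing these two equations in the frame and multiplying by $V^{\hat0}$, we obtain
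\[
X=X_0+(\ell^0-1)\p_s-\hat\Lambda_{\varpi(V)+V^{\hat0}\varpi(z)}+(PK\mathbf w)^k\p_k .
\]
The components of the frame are smooth functions of $h$. By Lemma \ref{LK}(ii) and \eqref{classes},
\begin{equation}\label{conn}
\varpi(V)\in\ve_1\cG,\qquad V^{\hat0}\varpi(e_i)\in\ve_1\cB .
\end{equation}
It remains to treat the last term of $X$. We split $\mathbf w=\ell/\ell^{\hat0}+z$. By \eqref{Kl}, $PK\ell\in\cA Z^{\le1}\gamma$.

Let $Y=PKz=PK'z\in z\,\ve_1\cM$. By \eqref{split}, $Y^k\p_k=Y^k\Lambda_k+(\bw\cdot Y)\,\bw\cdot\p_{\bw}$. The first term has the required form. For the second one,
\[
\bw\cdot Y=\frac{K(\ell,z)}{\ell^{\hat0}}+2\bs(Kz)^{\hat0},\qquad g(\ell,z)=\ell^{\hat0}\,\bw\cdot z .
\]
By \eqref{Kl} and Lemma \ref{LK}(iii), this gives
\[
\bw\cdot Y\in(\bw\cdot z)\ve_1\cG+\bs z\,\ve_1\cM+z\,\cA Z^{\le1}\gamma .
\]
The first two terms have the required form, because \eqref{split} implies
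\[
(\bw\cdot z)\,\bw\cdot\p_{\bw}=X_0-\p_s-z_j\Lambda_j,\qquad2\bs\,\bw\cdot\p_{\bw}=\bw_j\Lambda_j .
\]
We are left with terms in $\cS\cA(Z^{\le1}\gamma)\p_k$. They are supported in the exterior, where $\mu+|\bs|=-\bw\cdot z$. There,
\[
(\mu+|\bs|)\p_k=-(\bw\cdot z)\Lambda_k-\bw_k(X_0-\p_s-z_j\Lambda_j).\qedhere
\]
\end{proof}

\subsection{The top order term in the exterior}

After $N$ commutations, the last type of coefficient in Lemma \ref{LX} produces $Z^{N+1}\gamma/(\mu+|\bs|)$. This is too singular to be estimated directly. The next lemma shows that its main part is a derivative along $V$.

\begin{lemma}\label{Lext}
Let $|I'|=N+1$. Then $Z^{I'}\gamma=V\mathsf a+\mathsf r$, where $\mathsf a\in H^1$ vanishes in a neighborhood of the interior, and
\[
\big\||\sigma|^{-1}(|\mathsf a|+|\mathsf r|)+|\sigma|^{-1/2}|Z\mathsf a|+|D\mathsf a|\big\|_{(\frac12+a)}\lesssim\ve_1 .
\]
\end{lemma}

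\begin{proof}
We work in the variables $(s,\sigma,\omega)$. Write $Z^{I'}\gamma=Z\gamma_I$, where $\gamma_I=Z^I\gamma$ and $|I|=N$. By Lemma \ref{Lbeta},
\begin{equation}\label{gI}
\|\sigma^{-1}\gamma_I\|_{(a)}+\|D\gamma_I\|_{(a)}\lesssim\ve_1 .
\end{equation}
We decompose $\gamma_I$ with a smooth dyadic partition of unity $\chi_\lambda(\sigma)$. The part away from the cone goes into $\mathsf r$. So does the part with $|\sigma|$ below a sufficiently small threshold, because $|Z^{\le N+1}\gamma|\le C_T|\sigma|$.

It thus suffices to decompose $Z\gamma_\lambda$, where $\gamma_\lambda=\chi_\lambda\gamma_I$, with uniform bounds and with supports in $|\sigma|\sim\lambda$. The conclusion is stable under multiplication by elements of $\cG$. So we may replace $Z$ by $\sigma\p_\sigma$, by $V$, or by a rotation $\Omega$. In the first case we take $\mathsf a=0$, and in the second case $\mathsf a=\gamma_\lambda$. It remains to treat $\Omega$.

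\noindent$\bullet$\quad\textbf{Step 1: an equation for $\gamma_I$.}
Let $\mathcal R$ be the set of sums of terms $VF$, $\sigma DF$ and $F$, with $\|F\|_{(a)}\lesssim\ve_1$. It is stable under multiplication by $\cG$.

We expand $t^4K\cdot K$ by \eqref{ginv}. Besides \eqref{qq}, we find the terms
\[
K(V,n)^2,\qquad\sigma K(V,n)K(n,n),\qquad K(V,\bD)K(n,\bD),\qquad K(V,V)K(n,n).
\]
By \eqref{Kl}, Lemma \ref{LK}(iii) and \eqref{prod}, all but the last one lie in $t^4\ve_1\cG$. Since $K(V,V)=\frac12V(t^2\sigma\beta)$, the last one lies in $t^4(\cG\,V\beta+\ve_1\cG)$.

Now \eqref{Ray} and Lemma \ref{LK}(i) show that $g^{ij}\bD_i\bD_j\gamma-2\Ric(V,V)$ is a sum of terms in $\cG\,VF$, $\cG\,\sigma DF$ and $\cG F$, with $F\in\ve_1\cG$. We apply $Z^I$. The commutators are $O(\ve_1)$ in $\|\cdot\|_{(a)}$, since $F$ and $Z\gamma$ lie in $\ve_1\cG$. Using the bound on $\Ric(V,V)$ in \eqref{BA}, we get $g^{ij}\bD_i\bD_j\gamma_I\in\mathcal R$.

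Finally, we express $\bD_i$ through $V$, $\sigma\p_\sigma$ and the rotations. By \eqref{gI}, only the purely angular second derivatives survive modulo $\mathcal R$. Thus
\begin{equation}\label{ang}
\Big(\Delta_\omega+\sum b\,\Omega\Omega'\Big)\gamma_I\in\mathcal R,\qquad b\in\ve_1\cG .
\end{equation}

\noindent$\bullet$\quad\textbf{Step 2: inversion at scale $\lambda$.}
Let $\tilde\chi_\lambda$ be a slightly wider cutoff. On $\R_\sigma\times\mathbb S^2$, consider
\[
\mathcal P=1-\lambda^2\p_\sigma^2-\lambda\Big(\Delta_\omega+\tilde\chi_\lambda\sum b\,\Omega\Omega'\Big).
\]
Let $H^2_\lambda$ be the Sobolev space defined by the fields $\lambda\p_\sigma$ and $\lambda^{1/2}\Omega_{ij}$. For each $s$, a Neumann series shows that $\mathcal P:H^2_\lambda\to L^2$ is invertible, uniformly in $\lambda$.

Let $L_\lambda$ be the field $L$ of \eqref{VL} with its coefficients frozen at $\sigma=-\lambda$. Since $\p_\sigma b_{ij}\in\cB$, the coefficients of $L-L_\lambda$ and their first $Z$ derivatives are $O(\lambda^{1/2})$ on $|\sigma|\sim\lambda$. Let $Y$ range over
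\[
L_\lambda,\qquad\lambda\p_\sigma,\qquad\lambda^{1/2}\Omega_{ij},\qquad1 .
\]
Each commutator $[\mathcal P,Y]$ is uniformly bounded from $H^2_\lambda$ to $L^2$.

From now on, norms include an $L^2$ integration in $s$ over $R/2\le t\le R$. Put $e=\ve_1(R)\lambda^{1/2-a}$. By \eqref{gI} and \eqref{ang},
\[
\mathcal P\gamma_\lambda=\lambda\sum_YYF_Y,\qquad\|F_Y\|_{L^2}\lesssim e .
\]
Set $\Psi_Y=\lambda\mathcal P^{-1}F_Y$, and then subtract $\mathcal P^{-1}\sum_Y[\mathcal P,Y]\Psi_Y$ from $\Psi_1$. We obtain
\[
\gamma_\lambda=\sum_YY\Psi_Y,\qquad\|\Psi_Y\|_{H^2_\lambda}\lesssim\lambda e .
\]
Let $\mathsf a_0=\tilde\chi_\lambda\Omega\Psi_{L_\lambda}$. Applying $\tilde\chi_\lambda\Omega$ to the last identity, we find
\[
\|\Omega\gamma_\lambda-L_\lambda\mathsf a_0\|_{L^2}+\|\mathsf a_0\|_{L^2}+\|\lambda\p_\sigma\mathsf a_0\|_{L^2}+\|\lambda^{1/2}\nabla_\omega\mathsf a_0\|_{L^2}\lesssim\lambda^{1/2}e .
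\]
With \eqref{gI}, this also gives $\|\p_s\mathsf a_0\|_{L^2}\lesssim e$. By \eqref{VL}, the function $\mathsf a=\mathsf a_0/\ell^0$ satisfies $\|V\mathsf a-L_\lambda\mathsf a_0\|_{L^2}\lesssim\lambda^{1/2}e$. Since $\lambda^{-1/2}e=\ve_1(R)\lambda^{-a}$, these are the required bounds.
\end{proof}

\subsection{Proof of Proposition \ref{Pvlasov}}\label{proofvlasov}

Write $X'=(1+b_0)^{-1}X=X_0+\sum b'_WW$, and set
\[
\Xi=\ve t^{-2}\rho^{-2-a}m^{q/2},\qquad G_I=\Xi^{-1}W^If,\qquad\mathsf D=1+\mu|\bs|^{2a-1}.
\]
On $\{t\le3\}\cup\{|\xi|\ge3\}$, each $W$ is a combination of $t\p_\mu$ and $\langle v\rangle\p_v$ whose coefficients have bounded $\cW$ derivatives up to order $N$. So \eqref{local} gives $|G_I|\lesssim1$ there for $|I|\le N$.

Below, $\mathbf b$ denotes various nonnegative spacetime functions with $\|\mathbf b\|_{(\frac12+a+j\kappa)}\lesssim1$ for some $j\le100$. In particular, $\|\mathbf b\|_{(\frac12+2a)}\lesssim1$.

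\noindent$\bullet$\quad\textbf{Step 1: the commuted equation.}
By Lemmas \ref{Lbeta}, \ref{LW}(i), \ref{LX} and by \eqref{chain},
\begin{equation}\label{bW}
|W^Jb'_W|\lesssim\ve_1(1+\rho|\sigma|^{-\kappa})\quad(|J|\le7),\qquad|W^Jb'_W|\lesssim\mathbf b\quad(|J|\le N).
\end{equation}
There is one exception to the second bound. When $|J|=N$, there are additional terms containing $Z^{I'}\gamma/(\mu+|\bs|)$ with $|I'|=N+1$. We call them exceptional. Terms with fewer derivatives of $\gamma$ are covered by $|Z^{\le N}\gamma|\lesssim|\sigma||Z^{\le N}\beta|$.

We use Lemma \ref{LW}, and we replace $X_0$ by $X'-\sum b'_WW$ whenever it appears in a bracket. Induction on $|I|$ gives
\[
X'W^If=\sum_{1\le|J|\le|I|}(C^0_{IJ}+C^1_{IJ})W^Jf,\qquad C^0_{IJ}\in\cS .
\]
Here $C^1_{IJ}$ is a polynomial over $\cS$ in derivatives of the $b'_W$. It has no constant term and degree at most $N+1$. Each of its monomials contains at most $|I|-|J|+1$ derivatives.

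Order the words first by length, and then by the number of factors from $\cW_2$. By Lemma \ref{LW}(ii), the matrix $C^0$ is triangular with nonpositive diagonal. We can therefore fix constants $d_I>0$ such that
\[
\sum_{I,J}d_IC^0_{IJ}G_IG_J\le\frac a4\sum_Id_IG_I^2 .
\]

Since $\rho^2\le2\mu$, a product of at most $N+1$ factors obeying the first bound in \eqref{bW} is $O(\ve_1\mathsf D)$. We also have $X'\log\Xi=a-\delta+O(\ve_1\mathsf D)$. To produce the damping $\mathsf D$, we use the bounded weight $p=c_0\operatorname{sgn}(\bs)|\bs|^{2a}$. Since $X'\bs=\mu+O(|\sigma|^{1-\kappa})$,
\begin{equation}\label{ghost}
X'p=2ac_0\big(\mathsf D+O(1)\big).
\end{equation}
We fix $c_0>0$ small.

\noindent$\bullet$\quad\textbf{Step 2: the pointwise estimate.}
Let $E=e^{-p}\sum_{|I|\le7}d_IG_I^2$. Only the first bound in \eqref{bW} is needed at this order. So Step 1 gives $X'E\le-c\,\mathsf DE$ for some $c>0$. Every backward characteristic reaches $\{t\le3\}\cup\{|\xi|\ge3\}$. Hence
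\begin{equation}\label{Glow}
|G_I|\lesssim1,\qquad|I|\le7 .
\end{equation}

\noindent$\bullet$\quad\textbf{Step 3: the normal form.}
Let $|I|\le N$. If a monomial of $C^1_{IJ}$ has a factor with more than $7$ derivatives, then $|J|\le6$. By \eqref{bW} and \eqref{Glow}, its contribution to $X'G_I$ is $O(\mathbf b)$, apart from exceptional terms.

An exceptional term has the form $\mathsf c\,Z^{I'}\gamma$. Here $\mathsf c$ is the product of $(\mu+|\bs|)^{-1}$, of some $G_J$ with $|J|=1$, and of low order coefficients. On spacetime functions, $X_0$ is a combination of the $Z$ with coefficients $O(1+\mu/|\sigma|)$. Therefore $\tilde{\mathsf c}=(1+b_0)\mathsf c$ satisfies
\[
(\mu+|\sigma|)|\tilde{\mathsf c}|+|\sigma||X'\tilde{\mathsf c}|\lesssim|\sigma|^{-50\kappa}.
\]
We apply Lemma \ref{Lext}. The field $X$ acts on $\mathsf a$ as $V+V^{\hat0}z^ie_i$, and $|g(\ell,z)|\lesssim\mu+|\sigma|$. By \eqref{frame},
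\[
V\mathsf a=X\mathsf a+O\big((\mu+|\sigma|)|D\mathsf a|+\rho|Z\mathsf a|\big).
\]
Since $\rho\lesssim(\mu+|\sigma|)|\sigma|^{-1/2}$ and $\mathsf D\lesssim(\mu+|\sigma|)/|\sigma|$, we conclude that
\[
\mathsf c\,Z^{I'}\gamma=X'(\tilde{\mathsf c}\,\mathsf a)+O(\mathbf b),\qquad\mathsf D\,|\tilde{\mathsf c}\,\mathsf a|\lesssim\mathbf b .
\]
Let $\tilde G_I$ be $G_I$ minus the corresponding terms $\tilde{\mathsf c}\,\mathsf a$. Then $|\tilde G_I-G_I|\lesssim\mathbf b/\mathsf D$, and
\[
X'\tilde G_I+(a-\delta)\tilde G_I=\sum_J\big(C^0_{IJ}+O(\ve_1\mathsf D)\big)\tilde G_J+O(\mathbf b).
\]
As in Step 2, the energy $\tilde E=e^{-p}\sum_{|I|\le N}d_I\tilde G_I^2$ satisfies
\begin{equation}\label{Ehigh}
X'\tilde E+c\,\mathsf D\tilde E\lesssim\mathbf b^2/\mathsf D .
\end{equation}

\noindent$\bullet$\quad\textbf{Step 4: integration over the phase space.}
Put $d\nu=\rho^{-2-a}m^{q/2-3}dw$. Since $4<q\le5$, the integral of $m^{q/2-3}$ over a ball of radius $r$ is $O(r^{q/2})$. We also have $21a<q/2-2$. Summing over dyadic values of $\rho$, we get
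\begin{equation}\label{q4}
\sup_{\bw}\int_{|w|<1}\rho^{-20a}\,d\nu\lesssim1 .
\end{equation}
Moreover, $\mathsf D^{-1}\le\mathsf D^{-10a}\lesssim|\sigma|^{5a}\rho^{-20a}$. Let $d\mathfrak m=t^{1/2}ds\,d\bw\,d\nu$. From \eqref{q4} and $\|\mathbf b\|_{(\frac12+2a)}\lesssim1$,
\[
\int_{t\le R}\big(\mathsf D+\mathbf b^2/\mathsf D\big)\,d\mathfrak m\lesssim R^{1/2}.
\]
The divergence of $X_0$ with respect to $d\mathfrak m$ is $\frac12+(2+a)-3<0$. The divergence of $X'-X_0$ is $O(\ve_1\mathsf D)$.

We multiply \eqref{Ehigh} by a cutoff that equals $1$ on $\{t\ge3,\ |\xi|\le3\}$ and vanishes for $t\le2$ and for $|\xi|\ge4$. We then integrate over $\{t\le R\}$. The boundary term at $t=R$ is nonnegative. The sets $\{\rho=0\}$ and $\{m=0\}$ contribute nothing, as one sees by using cutoffs in $\log\rho$ and $\log m$. Indeed, for fixed $T$ the functions $G_I$, $X'\log\rho$ and $X'\log m$ are bounded, and $\tilde E$ is integrable. Returning from $\tilde G_I$ to $G_I$, we obtain
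\begin{equation}\label{Ghigh}
\sum_{|I|\le N}\int_{R/2\le t\le R}\mathsf D\,G_I^2\,d\nu\,ds\,d\bw\lesssim1 .
\end{equation}

\noindent$\bullet$\quad\textbf{Step 5: the energy-momentum tensor.}
We apply the fields $\bar Z$ to the frame components in \eqref{Tw}. We write $\Lambda_i$ as $\hat\Lambda_i$ minus its $w$ part, and we integrate the latter by parts. It is tangent to $\{m=0\}$, so this produces only smooth factors. For $j\le N$ we find
\[
|\bar Z^{\le j}(t^2\mathbf T^{\hat\alpha\hat\beta})|\lesssim\ve\sum_{|I|\le j}\int|G_I|\,d\nu,\qquad
\Big|\bar Z^{\le j}\frac{\Ric(V,V)}{(\ell^{\hat0})^2}\Big|\lesssim\ve\sum_{|I|\le j}\int(\mu+|\sigma|)|G_I|\,d\nu .
\]
The pointwise bound now follows from \eqref{Glow} and \eqref{q4}. The two $L^2$ bounds follow from the Cauchy-Schwarz inequality, \eqref{q4}, \eqref{Ghigh} and $\mu+|\sigma|\lesssim|\sigma|^{1-2a}\mathsf D$. Finally, \eqref{chain} and $\cA\subset\cG$ let us return to the fields $Z$ and to wave coordinate components.\qed

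\subsection{Geodesic completeness}

\begin{lemma}\label{complete}
If every $T\ge4$ is admissible, then $g$ is future causally geodesically complete.
\end{lemma}

\begin{proof}
The Christoffel symbols are bounded on bounded time intervals, and $|h|$ is small. So every future causal geodesic extends to all values of $t$, and it lies in $\{|\xi|\le3\}$ from some time $t_0$ on.

Consider first a timelike geodesic. By \eqref{conn},
\[
|X'\log v^{\hat0}|\lesssim\ve_1(1+\rho|\sigma|^{-\kappa})\lesssim\epsilon^{1/2}\mathsf D .
\]
Since $p$ is bounded and $X's=1+O(\ve_1)$, \eqref{ghost} shows that the integral of $\mathsf D$ along the geodesic from $t_0$ to $t$ is $O(1+\log(t/t_0))$. Hence
\[
v^{\hat0}(t)\le C(t/t_0)^{1/2}v^{\hat0}(t_0),
\]
with a constant $C$ independent of the geodesic. This inequality does not depend on the normalization of $v$. It therefore extends to null geodesics, by continuous dependence on the initial velocity. In both cases the affine parameter is comparable to $\int dt/v^{\hat0}$, which diverges.
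\end{proof}

\end{document}
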